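\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Lg}{{\mathcal L}}
\newcommand{\na}{\nabla_{\!\alpha}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Symmetry for inequalities of Grushin type]{Symmetry in Sobolev and Caffarelli-Kohn-Nirenberg inequalities of Grushin type via ground states of linearized operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Grushin operator; Caffarelli-Kohn-Nirenberg inequality; extremal functions; radial symmetry; uniqueness; non-degeneracy; Emden-Fowler transformation; hyperbolic space}


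\begin{abstract}
We classify the positive solutions of the critical Grushin equation, in all dimensions and for every order of degeneracy. They are radial in both groups of variables, unique up to the invariances of the equation, and non-degenerate. This identifies the extremals of the Sobolev inequality for the Grushin gradient. For the corresponding Caffarelli-Kohn-Nirenberg inequalities we find an explicit region of symmetry, which is the optimal one in the Euclidean case.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{Sec:Intro}

Let $(x,y)\in\R^m\times\R^k=\R^N$ and $\alpha\ge0$. The \emph{Grushin gradient} and the associated homogeneous dimension are
\[
\na:=\big(\nabla_x\,,\,\beta\,|x|^\alpha\,\nabla_y\big)\quad\mbox{and}\quad Q:=m+\beta\,k\;,\quad\mbox{where}\quad\beta:=1+\alpha\;.
\]
We are interested in the extremals of the inequalities
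\begin{equation}\label{CKN}
\left(\int_{\R^N}\frac{|w|^p}{|x|^{b\,p}}\;dx\,dy\right)^{2/p}\le C_{a,b}\int_{\R^N}\frac{|\na w|^2}{|x|^{2\,a}}\;dx\,dy\quad\forall\;w\in\D_a\;.
\end{equation}
Here $C_{a,b}$ is the best constant, $\D_a$ is the completion of $C_c^\infty(\R^N)$ for the norm defined by the right-hand side, and invariance under the dilations $\delta_R(x,y):=(R\,x,R^\beta y)$ imposes
\[
p=\frac{2\,Q}{Q-2+2\,(b-a)}\;.
\]
The inequality holds if $m\ge2$, $a<a_c:=\frac{m-2}2$ and $a\le b<a+1$, provided $p$ is finite (see Section~\ref{Sec:Cylinder}). It also holds for $a=b=0$ whenever $Q>2$, see~\cite{FGW}, and it is then called the \emph{Sobolev inequality for the Grushin gradient}. The question is whether the extremals are radial in~$x$. If $a<0$, or if $\alpha>0$ and $k\ge1$, a rearrangement in $x$ may increase the right-hand side.

For $k=0$, \eqref{CKN} is the inequality of Caffarelli, Kohn and Nirenberg~\cite{CKN}, and the answer is known. Symmetry holds for $a\ge0$, see~\cite{CC}. For $a<0$, it fails below a curve $b=b_{\rm FS}(a)$, as was shown by V.~Felli and M.~Schneider~\cite{FS} after the work of F.~Catrina and Z.-Q.~Wang~\cite{CW}. In~\cite{DEL12}, J.~Dolbeault, M.J.~Esteban and M.~Loss obtained the first explicit region of symmetry for $a<0$ from estimates on the lowest eigenvalue of a Schr\"odinger operator. They reached the curve $b_{\rm FS}$ in~\cite{DEL16}, by a method based on a nonlinear flow. The threshold for $\mathrm L^q$ norms of the gradient has recently been determined in~\cite{FLZ}.

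Much less is known when $k\ge1$. If $\alpha=0$, \eqref{CKN} is due to V.~Maz'ya~\cite{Mazya}, and results of symmetry and of symmetry breaking can be found in~\cite{GM,MS}. If $\alpha>0$, the difficulty is already present for $a=b=0$. The Euler-Lagrange equation is then the \emph{critical Grushin equation}
\begin{equation}\label{Grushin}
-\,\Lg w=w^{\frac{Q+2}{Q-2}}\quad\mbox{in}\quad\R^N\,,\qquad\Lg:=\Delta_x+\beta^2\,|x|^{2\alpha}\,\Delta_y\;.
\end{equation}
The classification of its positive solutions, that is, the analogue of the theorem of Caffarelli, Gidas and Spruck~\cite{CGS}, was undertaken by R.~Monti and D.~Morbidelli in~\cite{MM}. They proved that every solution has a hyperbolic symmetry in the variables $(|x|,y)$. They deduced uniqueness for $m=k=1$, and also for $m\ge3$, $k=1$ among solutions which are assumed to be radial in $x$. Uniqueness in the radial class was later extended to most dimensions in~\cite{MS,DSWZ}. See also~\cite{Beckner,Monti} for the inequality, and~\cite{JL,GV} for the Yamabe equation on groups of Heisenberg type, which reduces to~\eqref{Grushin} with $\alpha=1$ for functions that are radial in~$x$. The method of moving planes~\cite{GNN} does not apply in the $x$ directions, because a reflection creates a multiple of $\Delta_yw$, which changes sign. As far as we know, radial symmetry in $x$ has remained open for $m\ge2$ and general $\alpha$, even for extremals.

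Our main result solves this problem. It requires no assumption of symmetry, of decay or of finite energy.

\begin{theorem}\label{Thm:Main}
Let $m\ge1$, $k\ge1$ and $\alpha>0$. Equation~\eqref{Grushin} has a positive solution $w_*\in C^2(\R^N)\cap\D_0$, depending only on $|x|$ and $|y|$, with the following properties.
\begin{enumerate}
\item[(i)] The positive $C^2$ solutions of~\eqref{Grushin} are exactly the functions
\begin{equation}\label{Family}
R^{\frac{Q-2}2}\,w_*\big(R\,x,R^\beta(y-y_0)\big)\;,\quad R>0\;,\quad y_0\in\R^k\,.
\end{equation}
\item[(ii)] The extremals of~\eqref{CKN} for $a=b=0$ are the non-zero multiples of these functions.
\item[(iii)] The kernel in $\D_0$ of $-\Lg-\frac{Q+2}{Q-2}\,w_*^{4/(Q-2)}$ is spanned by the $k+1$ derivatives of~\eqref{Family} with respect to $R$ and $y_0$, at $R=1$, $y_0=0$.
\end{enumerate}
\end{theorem}

For $\alpha=1$ everything is explicit. The function $F=(1+|x|^2)^2+|y|^2$, which is familiar from~\cite{JL,GV,Beckner}, satisfies $|\na F|^2=16\,|x|^2F$, $\Lg F=4\,m+4\,(Q+2)\,|x|^2$ and $\int_{\R^N}F^{-Q/2}=\pi^{N/2}\,\Gamma(N/2)/\Gamma(N)$. This gives the following consequence.

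\begin{corollary}\label{Cor:Explicit}
Let $\alpha=1$. For all $m\ge1$ and $k\ge1$ one can take
\[
w_*(x,y)=\left(\frac{m\,(Q-2)}{(1+|x|^2)^2+|y|^2}\right)^{\frac{Q-2}4},
\]
and
\[
\frac1{C_{0,0}}=m\,(Q-2)\left[\frac{\pi^{N/2}\,\Gamma(N/2)}{\Gamma(N)}\right]^{2/Q}.
\]
\end{corollary}

Our second result deals with the weighted inequalities. It involves the functions
\begin{gather*}
\gamma_a:=\min\Big\{1\,,\sqrt{(a_c-a)^2+m-1}-(a_c-a)\Big\}\;,\\
b_\star(a):=a+1-\frac{Q\,\gamma_a^2}{\gamma_a^2+\beta\,k\,\gamma_a+m-1}\;.
\end{gather*}

\begin{theorem}\label{Thm:Weights}
Let $m\ge2$, $k\ge0$, $\alpha\ge0$, $a<a_c$ and $b_\star(a)\le b<a+1$. Unless $a=b=\alpha\,k=0$, every extremal of~\eqref{CKN} is radial in $x$.
\end{theorem}

The excluded case is the classical Sobolev inequality, which is invariant under translations in $x$. For $a\ge0$ we have $b_\star(a)=a$. For $k=0$ and $a<0$ we find
\[
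b_\star(a)=\frac{m\,(a_c-a)}{2\,\sqrt{(a_c-a)^2+m-1}}+a-a_c=b_{\rm FS}(a)\;.
\]
Hence Theorem~\ref{Thm:Weights} contains the optimal result of~\cite{DEL16} on extremals, with a short proof that uses no flow. For $k\ge1$ we do not claim that $b_\star$ is the exact threshold, but it is asymptotically sharp as $p\to2$: see Remark~\ref{Rem:Breaking}. As an example, take $a=-\frac12$. Then $\gamma_a^2=(m-1)(1-\gamma_a)$ and $\frac12<\gamma_a<1$, which gives $b_\star(-\frac12)<0$. The extremals of
\[
\left(\int_{\R^N}|w|^{\frac{2Q}{Q-1}}\,dx\,dy\right)^{\frac{Q-1}Q}\le C_{-1/2,0}\int_{\R^N}|x|\,|\na w|^2\,dx\,dy
\]
are therefore radial in $x$ for all $m\ge2$, $k\ge0$ and $\alpha\ge0$.

As in~\cite{DEL12}, we obtain symmetry from the lowest eigenvalue of a linear operator. Here it is the linearized operator, restricted to a half-space. For Theorem~\ref{Thm:Main}, we move a hyperplane $\{x_1=\lambda\}$ and follow this eigenvalue, without comparing the solution with its reflection. The ground state is a decreasing function of $|y|$, so that the term $\Delta_yw$ has a sign once it is integrated against it. This prevents the eigenvalue from vanishing before the hyperplane reaches the origin. The idea of deducing symmetry from the sign of such an eigenvalue, when the nonlinearity is convex, is due to F.~Pacella~\cite{Pacella}. For Theorem~\ref{Thm:Weights}, we use that the derivatives of a non-symmetric extremal are themselves ground states on half-spaces. They are thus larger where the extremal is larger, and this contradicts an identity of Kazdan-Warner type~\cite{KW}.

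\medskip The plan is as follows. In Section~\ref{Sec:Cylinder} we transfer the problem to a cylinder with hyperbolic base and introduce the eigenvalue. Radial symmetry of the solutions of~\eqref{Grushin} is proved in Section~\ref{Sec:Proof}, and the proof of Theorem~\ref{Thm:Main} is completed in Section~\ref{Sec:Uniqueness}. Section~\ref{Sec:Weights} contains the proof of Theorem~\ref{Thm:Weights}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hyperbolic cylinders and eigenvalues on half-spaces}\label{Sec:Cylinder}

\subsubsection*{Emden-Fowler transformation}

Let $h:=\beta\,k$, $\kappa:=\frac{Q-2}2-a$ and
\[
t=|x|^\beta\,,\quad\omega=\frac x{|x|}\in\Sp^{m-1}\,,\quad u(t,y,\omega)=|x|^\kappa\,w(x,y)\;.
\]
We denote by $\Hy$ the half-space $\{(t,y):t>0\}$ with the metric $(dt^2+dy^2)/(\beta\,t)^2$. It is the hyperbolic space of dimension $k+1$ and curvature $-\beta^2$, or a line if $k=0$. The spectrum of $-\Delta$ on $\Hy$ starts at $h^2/4$. Geodesic polar coordinates about the point $o:=(1,0)$ are written $(s,\sigma)\in[0,\infty)\times\Sp^k$, so that
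\[
\cosh(\beta\,s)=\frac{1+t^2+|y|^2}{2\,t}\;.
\]
On the cylinder $\C:=\Hy\times\Sp^{m-1}$, the volume element is $\beta^{-k}\,|x|^{-Q}\,dx\,dy$, and
\begin{equation}\label{Power}
|\nabla f|=|x|\,|\na f|\;,\qquad\Delta|x|^r=r\,(r-h)\,|x|^r\quad\forall\;r\in\R\;.
\end{equation}
With
\[
\Lambda:=(a_c-a)^2\quad\mbox{and}\quad\Lambda_0:=\kappa\,(\kappa-h)=\Lambda-\tfrac14\,h^2\,,
\]
an integration by parts gives, for $w\in C_c^\infty(\{x\neq0\})$,
\[
\int_{\R^N}\frac{|\na w|^2}{|x|^{2a}}=\beta^k\int_\C\big(|\nabla u|^2+\Lambda_0\,u^2\big)\;,\qquad\int_{\R^N}\frac{|w|^p}{|x|^{bp}}=\beta^k\int_\C|u|^p\,.
\]
In $\{x\neq0\}$, the Euler-Lagrange equation of~\eqref{CKN} is thus equivalent to
\begin{equation}\label{EL}
-\,\Delta u+\Lambda_0\,u=u^{p-1}\quad\mbox{on}\quad\C\;.
\end{equation}
If $a<a_c$, then $C_c^\infty(\{x\neq0\})$ is dense in $\D_a$ and $\Lambda>0$. In that case $\D_a$ is identified with $H^1(\C)$, and~\eqref{CKN} is the Sobolev embedding on the $N$-dimensional manifold $\C$.

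To restate Theorem~\ref{Thm:Weights}, let $n:=\frac{2\,p}{p-2}=\frac Q{1+a-b}$ and define $\gamma>0$ and $\Lambda_\star(p)$ by
\begin{equation}\label{gamma}
n\,\gamma^2=\gamma^2+h\,\gamma+m-1\;,\qquad\Lambda_\star(p):=\frac14\left(\frac{m-1}\gamma-\gamma\right)^2.
\end{equation}
Since $\gamma$ decreases with $n$, the condition $b\ge b_\star(a)$ means $\gamma\le\gamma_a$, that is, $\gamma\le1$ and $\Lambda\le\Lambda_\star(p)$. Equality holds in both if and only if $a=b=0$.

\begin{theorem}\label{Thm:Cylinder}
Let $m\ge2$, $p>2$, $\gamma\le1$ and $0<\Lambda\le\Lambda_\star(p)$. Assume that $\gamma<1$, or $\Lambda<\Lambda_\star(p)$, or $\alpha\,k>0$. Then the minimizers of
\[
\|u\|_{\mathrm L^p(\C)}^{-2}\int_\C\big(|\nabla u|^2+\Lambda_0\,u^2\big)
\]
in $H^1(\C)\setminus\{0\}$ do not depend on $\omega$.
\end{theorem}

\subsubsection*{Hyperbolic symmetry}

From here until the end of Section~\ref{Sec:Uniqueness}, we assume that $m,k\ge1$, $\alpha>0$ and $a=b=0$. Thus $p=\frac{2\,Q}{Q-2}$, and we write $\D=\D_0$. Let
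\[
d:=\big(|x|^{2\beta}+|y|^2\big)^{\frac1{2\beta}}\,,\qquad I(x,y):=\delta_{d^{-2}}(x,y)\;.
\]
The map $I$ acts on $\Hy$ as a reflection which fixes $o$. The \emph{Kelvin transform} $f\mapsto d^{2-Q}f\circ I$ is an isometry of $\D$ and leaves~\eqref{Grushin} invariant, see~\cite{MM}. We shall use the following theorem, which is proved there by the method of moving spheres.

\begin{lemma}\label{Lem:MM}{\rm\cite{MM}}
Let $w\in C^2(\R^N)$ be a positive solution of~\eqref{Grushin}. After a dilation and a translation in $y$ as in~\eqref{Family}, the function $u=|x|^{(Q-2)/2}\,w$ depends only on $s$ and $\omega$.
\end{lemma}

Such a solution will be called \emph{normalized}. It is radial in $y$ and equal to its Kelvin transform. Hence the functions $R^{Q-2}\,w\circ\delta_R=d^{2-Q}\,w\circ\delta_{1/R}\circ I$ are bounded in $C^2(\{1\le d\le2\})$, uniformly in $R\ge1$. It follows that
\begin{equation}\label{Decay}
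|\nabla_x^i\,\nabla_y^jw|\le C\,(1+d)^{2-Q-i-\beta j}\quad\mbox{for}\quad i+j\le2\;.
\end{equation}
The set $\{d<R\}$ has volume $C\,R^Q$. Consequently $w\in\D$ and
\[
V:=(p-1)\,w^{p-2}\in\mathrm L^{Q/2}(\R^N)\;.
\]

\subsubsection*{The linearized operator on a half-space}

For $\lambda\ge0$, let $\Sigma_\lambda$ be either $\{x_1>\lambda\}$ or $\{y_1>\lambda\}$, and let $\D(\Sigma_\lambda)$ be the set of the functions of $\D$ which vanish a.e.~outside $\Sigma_\lambda$. Given a normalized solution, we define
\begin{equation}\label{nu}
\nu(\lambda):=\sup\left\{\int_{\R^N}V\,\zeta^2\,:\,\zeta\in\D(\Sigma_\lambda)\,,\;\int_{\R^N}|\na\zeta|^2\le1\right\}.
\end{equation}
The operator $-\Lg-V$ is non-negative on $\D(\Sigma_\lambda)$ if and only if $\nu(\lambda)\le1$.

\begin{lemma}\label{Lem:nu}
The supremum in~\eqref{nu} is achieved by a non-negative function~$\zeta$. The function $\nu$ is continuous on $[0,\infty)$ and tends to $0$ at infinity. If $\Sigma_\lambda=\{x_1>\lambda\}$ and $w$ is non-increasing in $|y|$, then $\zeta$ can be chosen radial and non-increasing in $y$.
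\end{lemma}

\begin{proof}
If $\zeta_j$ converges weakly to $\zeta$ in $\D$, then a subsequence converges a.e., by Rellich's theorem in $\{x\neq0\}$. Since $\zeta_j^2$ is bounded in $\mathrm L^{p/2}$, whose dual is $\mathrm L^{Q/2}$, we get $\int V\zeta_j^2\to\int V\zeta^2$. This gives a maximizer, which can be replaced by its absolute value. It also shows that the non-increasing function $\nu$ is continuous from the left.

Continuity from the right follows from the density of $\bigcup_{\lambda'>\lambda}\D(\Sigma_{\lambda'})$ in $\D(\Sigma_\lambda)$. For $\{y_1>\lambda\}$, this density is obtained by translation. For $\{x_1>\lambda\}$, we use a cut-off in $x_1$ and the one-dimensional Hardy inequality
\begin{equation}\label{Hardy}
\int_{\Sigma_\lambda}\frac{\zeta^2}{(x_1-\lambda)^2}\le4\int_{\Sigma_\lambda}|\partial_{x_1}\zeta|^2\,.
\end{equation}
In the second case, a cut-off at infinity and a regularization then show that $C_c^\infty(\Sigma_\lambda)$ is dense in $\D(\Sigma_\lambda)$. By H\"older's inequality, $\nu(\lambda)\le C_{0,0}\,\|V\|_{\mathrm L^{Q/2}(\Sigma_\lambda)}$, which tends to $0$.

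For the last statement, take a maximizing sequence in $C_c^\infty(\Sigma_\lambda)$ and apply the symmetric decreasing rearrangement in $y$, for each fixed $x$. This preserves $\D(\Sigma_\lambda)$. It increases neither $\int|\nabla_x\zeta|^2\,dx\,dy$ nor, for any $x$, $\int|\nabla_y\zeta|^2\,dy$, and it does not decrease $\int V\zeta^2$. A weak limit has the required properties.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of radial symmetry}\label{Sec:Proof}

The essential part of Theorem~\ref{Thm:Main} is the following statement.

\begin{theorem}\label{Thm:Radial}
Every positive $C^2$ solution of~\eqref{Grushin} is radial in $x$.
\end{theorem}

\begin{proof}
We may assume that $w$ is normalized. Let $g:=\beta^2|x|^{2\alpha}$, and denote by $w_\lambda$ and $g_\lambda$ the compositions of $w$ and $g$ with the reflection across $\partial\Sigma_\lambda$. Then
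\begin{equation}\label{Reflected}
-\,\Delta_xw_\lambda-g_\lambda\,\Delta_yw_\lambda=w_\lambda^{p-1}\,.
\end{equation}
If $\Sigma_\lambda=\{x_1>\lambda\}$ with $\lambda>0$, then $g_\lambda<g$ in $\Sigma_\lambda$. In all other cases $g_\lambda=g$. By strict convexity, the function
\[
\mathcal R:=w_\lambda^{p-1}-w^{p-1}-V\,(w_\lambda-w)
\]
is non-negative, and it vanishes only where $w_\lambda=w$.

By~\eqref{Decay}, the function $\eta$ which is equal to $w_\lambda-w$ in $\Sigma_\lambda$ and to $0$ elsewhere belongs to $\D(\Sigma_\lambda)$. We test~\eqref{Grushin} and~\eqref{Reflected} with $\zeta\in\D(\Sigma_\lambda)$, which is legitimate since $g_\lambda\le g$ in $\Sigma_\lambda$, and subtract. The result is
\begin{equation}\label{Key}
\int_{\Sigma_\lambda}\big(\na\eta\cdot\na\zeta-V\eta\,\zeta\big)=\int_{\Sigma_\lambda}\mathcal R\,\zeta+\int_{\Sigma_\lambda}(g-g_\lambda)\,\nabla_yw_\lambda\cdot\nabla_y\zeta\;.
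\end{equation}
If $\nu(\lambda)=1$ and $\zeta$ is a maximizer in~\eqref{nu}, the left-hand side vanishes, by the Euler-Lagrange equation of $\zeta$.

\subsubsection*{First step} We claim that
\begin{equation}\label{Comparison}
g_\lambda=g\quad\mbox{and}\quad\nu(\lambda)\le1\quad\Longrightarrow\quad w\le w_\lambda\quad\mbox{in}\quad\Sigma_\lambda\;.
\end{equation}
Take $\zeta=\max\{-\eta,0\}$ in~\eqref{Key}. This gives
\[
\int_{\Sigma_\lambda}\mathcal R\,\zeta=-\int_{\Sigma_\lambda}\big(|\na\zeta|^2-V\zeta^2\big)\le0\;.
\]
Since $\mathcal R>0$ wherever $\zeta>0$, we conclude that $\zeta=0$.

\subsubsection*{Second step} We show that $w$ is non-increasing in $|y|$. Let $\Sigma_\lambda=\{y_1>\lambda\}$. Suppose that $\nu(\lambda)=1$ for some $\lambda>0$, and let $\zeta\ge0$ be a maximizer. By~\eqref{Key}, $\mathcal R\,\zeta=0$. The operator $\Lg$ is elliptic in $\{x\neq0\}$, so the strong maximum principle shows that $\zeta>0$ in at least one connected component of $\Sigma_\lambda\cap\{x\neq0\}$. In that component, $w=w_\lambda$. Hence there is some $x$ such that $w(x,\cdot)$ is symmetric with respect to both $\{y_1=\lambda\}$ and $\{y_1=0\}$. It is then periodic in $y_1$, which contradicts~\eqref{Decay}.

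By Lemma~\ref{Lem:nu}, it follows that $\nu(\lambda)<1$ for all $\lambda>0$ and that $\nu(0)\le1$. Now~\eqref{Comparison} applies to every $\lambda\ge0$ and gives the monotonicity.

\subsubsection*{Third step} Let $\Sigma_\lambda=\{x_1>\lambda\}$, and suppose again that $\nu(\lambda)=1$ for some $\lambda>0$. By the second step and Lemma~\ref{Lem:nu}, there is a maximizer $\zeta\ge0$ which is radial and non-increasing in $y$. The same is true of $w_\lambda$, because the reflection acts only on $x$. Therefore
\[
\nabla_yw_\lambda\cdot\nabla_y\zeta\ge0\;.
\]
The two integrals in the right-hand side of~\eqref{Key} are non-negative and their sum is zero. Since $\Sigma_\lambda$ does not meet $\{x=0\}$, we have $\zeta>0$ in $\Sigma_\lambda$, and thus $w_\lambda=w$ in $\Sigma_\lambda$. Subtracting~\eqref{Grushin} from~\eqref{Reflected}, we obtain $(g-g_\lambda)\,\Delta_yw=0$ in $\Sigma_\lambda$. So, for $x_1>\lambda$, the positive function $w(x,\cdot)$ is harmonic in $\R^k$ and tends to $0$ at infinity. This is impossible.

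\subsubsection*{Fourth step} Using Lemma~\ref{Lem:nu} once more, we get $\nu(\lambda)<1$ for all $\lambda>0$, and $\nu(0)\le1$. For $\lambda=0$ we have $g_\lambda=g$, and~\eqref{Comparison} gives
\[
w(x_1,x_2,\dots,x_m,y)\le w(-x_1,x_2,\dots,x_m,y)\quad\mbox{if}\quad x_1>0\;.
\]
The direction of the $x_1$ axis and its orientation are arbitrary. Hence $w$ is invariant under all reflections of $\R^m$ which fix the origin.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniqueness, extremals and non-degeneracy}\label{Sec:Uniqueness}

By Lemma~\ref{Lem:MM} and Theorem~\ref{Thm:Radial}, we are left with an ordinary differential equation. The uniqueness results of~\cite{MM,MS,DSWZ} apply to it under some restrictions on the parameters. We give an argument which covers all cases and also applies to the linearized equation. It combines the energy of M.K.~Kwong and Y.~Li~\cite{KL}, already used in~\cite{MS}, with a comparison function as in~\cite{SW}.

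\subsubsection*{1. The reduced equation}

Let $w$ be a normalized solution, $\rho:=\beta\,s$ and $U(\rho):=\beta^{-2/(p-2)}\,u(s)$. With $\tau:=\frac{Q-2}{2\,\beta}$, Equation~\eqref{EL} becomes
\begin{equation}\label{ODE}
U''+k\,\coth\rho\;U'+\tau\,(k-\tau)\,U+U^{p-1}=0\;,\quad U'(0)=0\;.
\end{equation}
On the set $\{y=0,\,|x|\le1\}$ we have $|x|=e^{-\rho/\beta}$. Since $r\mapsto w(r\,e_1,0)$ is positive, even and of class $C^2$, we find that, as $\rho\to\infty$,
\begin{equation}\label{Asymptotics}
e^{\tau\rho}\,U\ \mbox{has a positive limit}\,,\qquad U'/U=-\,\tau+O\big(e^{-2\rho/\beta}\big)\;.
\end{equation}

\subsubsection*{2. A positive energy}

Let $S:=\sinh\rho$ and
\[
\ell:=\frac{2\,k}{p+2}=\frac{k\,(Q-2)}{2\,(Q-1)}\;,\quad\eps:=(p-2)\,\ell=\frac{2\,k}{Q-1}\;,\quad v:=S^\ell\,U\;.
\]
Since $Q-1\ge\beta\,k$, we have
\begin{equation}\label{Exponents}
\ell\le\tau\;,\quad\eps\le\frac2\beta<2\;,\quad\eps+2\,\ell=p\,\ell=2\,(k-\ell)=\frac{k\,Q}{Q-1}\;.
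\end{equation}
Equation~\eqref{ODE} reads $S^\eps v''+\frac12\,(S^\eps)'\,v'+G\,v+v^{p-1}=0$, where
\[
G:=A\,S^\eps+B\,S^{\eps-2}\,,\quad A:=(\tau-\ell)\,(k-\tau-\ell)\;,\quad B:=\ell\,(1+\ell-k)\;.
\]
Hence the energy $J:=\frac12\,S^\eps\,(v')^2+\frac12\,G\,v^2+\frac1p\,v^p$ satisfies
\[
J'=\tfrac12\,G'\,v^2=\tfrac12\,S^{\eps-3}\,\cosh\rho\,\big[\,\eps\,A\,S^2-(2-\eps)\,B\,\big]\,v^2\,.
\]
We claim that $J>0$ on $(0,\infty)$. If $A<0$, then $\tau>\ell$ and $\tau>k-\ell$, so that $J(\infty)=0$ by~\eqref{Asymptotics} and~\eqref{Exponents}.

If $k=1$, then $B>0$ because $Q>2$. For $A\ge0$ we have $G>0$, and the claim is clear. For $A<0$, the function $J$ decreases to $0$.

If $k\ge2$, then $B<0$, and $J=O(\rho^{p\ell-2})$ tends to $0$ as $\rho\to0$. For $A\ge0$, the function $J$ is increasing. For $A<0$, it first increases and then decreases to $0$. The claim is proved.

\subsubsection*{3. Uniqueness}

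Let $U_1$ and $U_2$ correspond to two distinct normalized solutions, and let $f:=U_2/U_1$. A solution of~\eqref{ODE} is determined by its value at $0$, so we may assume that $f(0)>1$. We have
\begin{equation}\label{Wronskian}
\big(S^k\,U_1^2\,f'\big)'=S^k\,U_1^p\,f\,\big(1-f^{p-2}\big)\;.
\end{equation}
Thus $f'<0$ on a maximal interval $(0,\rho_*)$, with $0<\rho_*\le\infty$. By~\eqref{Asymptotics}, $f$ has a positive limit and $f'=O(e^{-2\rho/\beta})$, so that $S^k\,U_1^2\,f'=O(e^{-m\rho/\beta})$ at infinity. Whether $\rho_*$ is finite or not, $S^k\,U_1^2\,f'$ therefore vanishes at both ends of $(0,\rho_*)$, and~\eqref{Wronskian} implies that $f(\rho_*)<1$. Consider
\begin{equation}\label{X}
X:=f^2J_1-J_2=-\,\tfrac12\,S^\eps f'\,v_1\,\big(2\,f\,v_1'+f'\,v_1\big)+\tfrac1p\,v_1^p\,f^2\,\big(1-f^{p-2}\big)\;.
\end{equation}
Then $X(0_+)=0$ and $X'=2\,f\,f'J_1<0$ on $(0,\rho_*)$. Hence the limit of $X$ at $\rho_*$ is negative.

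On the other hand, the last term in~\eqref{X} is positive near $\rho_*$, and the preceding one tends to~$0$. This is obvious if $\rho_*$ is finite. If $\rho_*=\infty$, then $S^\eps f'$ and $v_1$ are bounded by~\eqref{Exponents}, while $f'\to0$. Moreover $v_1'=v_1\,(\ell\coth\rho+U_1'/U_1)\to0$, both for $\ell<\tau$ and for $\ell=\tau$. We have reached a contradiction, so there is at most one normalized solution.

\subsubsection*{4. Existence and regularity of the extremals}

This step is standard. Take a minimizing sequence with $\|w_j\|_p=1$. After dilations and translations in $y$, we may assume that
\[
\sup_{y_0\in\R^k}\int_{\{d(x,y-y_0)<1\}}|w_j|^p=\int_{\{d<1\}}|w_j|^p=\frac12\;.
\]
By the concentration-compactness principle~\cite{Lions}, either a subsequence converges strongly, or the whole mass of $|w_j|^p$ goes to infinity, or it concentrates at one point. The normalization excludes infinity and the points of $\{x=0\}$. The other points are excluded by Rellich's theorem, since $Q>N$. Hence an extremal exists.

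As $p>2$, an extremal cannot have both a positive and a negative part. A multiple $w$ of it is then a non-negative weak solution of~\eqref{Grushin}. By Moser's iteration and the Harnack inequality for $\Lg$, see~\cite{FL,FGW}, $w$ is locally bounded, positive and H\"older continuous. Its increments in $y$ solve linear equations of the same type, with locally bounded coefficients. The usual iteration on difference quotients of fractional order~\cite[Section~5.3]{CaCa} shows that $\nabla_yw$, and then $\nabla_y^2w$, are H\"older continuous. By~\eqref{Grushin}, so is the Euclidean Laplacian of $w$, and thus $w\in C^2(\R^N)$. We denote by $w_*$ the normalized solution. Statements (i) and (ii) of Theorem~\ref{Thm:Main} are proved.

\subsubsection*{5. Non-degeneracy}

Let $w=w_*$ and let $\mathcal K$ be the kernel of $-\Lg-V$ in $\D$. It has finite dimension, by the compactness observed in Lemma~\ref{Lem:nu}. Its elements are of class $C^2$, by the argument of Step~4. By~\eqref{Decay}, it contains the $k+1$ derivatives of~\eqref{Family}.

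We first prove that $\nu(0)<1$ for $\Sigma_0=\{x_1>0\}$. Otherwise $\nu(0)=1$, and there is a maximizer $\zeta>0$ which is radial and non-increasing in $y$. The restriction of $\partial_{x_1}w$ to $\Sigma_0$ belongs to $\D(\Sigma_0)$ and solves $(-\Lg-V)\,\partial_{x_1}w=\partial_{x_1}g\;\Delta_yw$. Testing with $\zeta$, we get
\[
\int_{\Sigma_0}\partial_{x_1}g\;\zeta\,\Delta_yw=0\;,
\]
where the integral converges absolutely by~\eqref{Decay} and~\eqref{Hardy}. The strong maximum principle, applied to $\partial_{y_1}w$, shows that $y\cdot\nabla_yw<0$ for $x\neq0$ and $y\neq0$. So the integral of $\Delta_yw(x,\cdot)$ over any ball centered at $0$ is negative. By the layer cake formula, $\int\zeta\,\Delta_yw\,dy<0$ for a.e.~$x$ with $x_1>0$. Since $\partial_{x_1}g>0$ in $\Sigma_0$, this is a contradiction. It follows that $\mathcal K$ contains no non-zero function which is odd in $x_1$. The direction being arbitrary, the elements of $\mathcal K$ are radial in $x$.

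After the Emden-Fowler transformation, $\mathcal K$ is a space of functions on $\Hy$. It is invariant under the reflections which fix $o$, because these are compositions of the Kelvin transform with dilations and with isometries of $\R^k$. Hence it is spanned by products $\phi(s)\,P(\sigma)$, where $P$ runs over all spherical harmonics of some degree $j$. If $j\ge1$, we can choose $P$ odd in $y_1$. Since $\nu(0)\le1$ for $\Sigma_0=\{y_1>0\}$, the restriction of such an element to $\Sigma_0$ is, up to a factor, a maximizer in~\eqref{nu}, and so is its absolute value. By the strong maximum principle it has no zero in $\Sigma_0\cap\{x\neq0\}$. This forces $j=1$ and determines $\phi$ up to a factor, which accounts for $k+1$ dimensions.

It remains to exclude $j=0$. Let $f(\rho)$ be the quotient of such an element by~$w$. We may assume that $f(0)>0$. As in~\eqref{Asymptotics}, $f$ has a finite limit and $f'=O(e^{-2\rho/\beta})$. We now have
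\[
\big(S^k\,U^2f'\big)'=-\,(p-2)\,S^k\,U^pf\;,
\]
and the function $X:=-\,S^\eps f'\,v\,v'-\frac{p-2}p\,v^pf$ satisfies $X(0_+)=0$ and $X'=2\,f'J$. Define $\rho_*$ as in Step~3. Then $f(\rho_*)<0$, and the limit of $X$ at $\rho_*$ is both negative and non-negative, for the same reasons as before. The proof of Theorem~\ref{Thm:Main} is complete.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Beyond the Sobolev case: symmetry for the weighted inequalities}\label{Sec:Weights}

We now prove Theorem~\ref{Thm:Cylinder}, and hence Theorem~\ref{Thm:Weights}. Up to a factor, a minimizer $u$ is a positive solution of~\eqref{EL}. The condition $\gamma\le1$ means $n\ge Q$, so that $p$ is at most critical in dimension $N$. Since $\C$ has bounded geometry, elliptic regularity shows that $u$ is smooth, belongs to $H^2(\C)$ and tends to $0$ at infinity. Using the isometries of the two factors, we may assume that its maximum is achieved at $(o,e_1)$. We write $\omega_1=\cos\theta$ and denote by $\bar f$ the composition of a function $f$ with the reflection $\omega_1\mapsto-\,\omega_1$.

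\subsubsection*{1. Reduction to two variables}

This is a known polarization argument, see~\cite{SmW,BWW}. Let $T$ be a reflection of one of the two factors of $\C$ which does not fix $(o,e_1)$, and let $\C'$ be the open half of $\C$ which contains this point. The function equal to $\max\{u,u\circ T\}$ in $\C'$ and to $\min\{u,u\circ T\}$ elsewhere is again a minimizer, and solves~\eqref{EL}. Hence $|u-u\circ T|$ solves a linear equation in $\C'$, where it is either positive or identically zero. In view of the position of the maximum, $u\ge u\circ T$ in $\C'$. As $T$ is arbitrary, $u$ depends only on $s$ and $\theta$, and it is non-increasing in each of them.

\subsubsection*{2. Comparison of the derivatives}

\begin{lemma}\label{Lem:Derivatives}
If $u$ depends on $\theta$, then
\[
u>\bar u\;,\quad|\partial_su|>|\partial_s\bar u|\;,\quad|\partial_\theta u|>|\partial_\theta\bar u|\quad\mbox{for}\quad s>0\;,\quad0<\theta<\tfrac\pi2\;.
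\]
\end{lemma}

\begin{proof}
Let $L:=-\Delta+\Lambda_0-(p-1)\,u^{p-2}$, and let $(\psi,\C')$ be one of the two pairs
\[
\big(-\sigma_1\,\partial_su\,,\;\{\sigma_1>0\}\big)\;,\qquad\Big(-\frac{\omega_2}{\sin\theta}\,\partial_\theta u\,,\;\{\omega_2>0\}\Big)\;.
\]
In both cases $\psi$ is the derivative of $u$ along a Killing field, so that $L\psi=0$. Moreover $\psi\in H^1_0(\C')$, $\psi\ge0$ in $\C'$ and $\psi\not\equiv0$. Since $\C'$ is connected, $\psi>0$ in $\C'$, and consequently $L$ is non-negative on $H^1_0(\C')$. The positivity of $\psi$ for the second pair also shows that $u>\bar u$ for $\omega_1>0$.

The function $\psi-\bar\psi$ vanishes on the boundary of $\C'':=\C'\cap\{\omega_1>0\}$, and
\begin{equation}\label{psi}
L\,(\psi-\bar\psi)=(p-1)\,\big(u^{p-2}-\bar u^{p-2}\big)\,\bar\psi>0\quad\mbox{in}\quad\C''\,.
\end{equation}
We test~\eqref{psi} with the negative part of $\psi-\bar\psi$ in $\C''$. As $L$ is non-negative, this negative part is zero. By~\eqref{psi} again, $\psi-\bar\psi$ cannot vanish at a point of $\C''$. The two choices of $\psi$ give the two inequalities on the derivatives.
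\end{proof}

\subsubsection*{3. An auxiliary function}

For a suitable choice of the axis, we have $1/t=E:=\cosh(\beta\,s)+\sigma_1\sinh(\beta\,s)$. Let $c(s)$ be the average of $|x|^{-\gamma}=E^{\gamma/\beta}$ over $\sigma\in\Sp^k$. For $k=0$, this is simply $\cosh(\gamma\,s)$. By~\eqref{Power},
\[
\Delta c=\gamma\,(\gamma+h)\,c\;,
\]
and $c+|c'|\le C\,e^{\gamma s}$. From $\partial_s^2E=\beta^2E$ and $\beta^2E^2-(\partial_sE)^2=\beta^2\,(1-\sigma_1^2)$, we deduce that
\[
\big(\partial_s^2-\gamma^2\big)\,E^{\gamma/\beta}=\gamma\,(\beta-\gamma)\,(1-\sigma_1^2)\,E^{\gamma/\beta-2}\,.
\]
Since $\gamma\le1\le\beta$, we obtain
\begin{equation}\label{c}
c''-\gamma^2\,c\ge0\;,\quad\mbox{with strict inequality if}\quad\alpha\,k>0\;.
\end{equation}

\subsubsection*{4. An identity of Kazdan-Warner type}

Let $\varphi:=c\,\omega_1$ and $Z:=\omega_1\nabla c-c\,\nabla\omega_1$. The mixed components of $\nabla Z$ are antisymmetric, and the Hessian of $\omega_1$ on the sphere is $-\,\omega_1$ times the metric. Using~\eqref{gamma}, we find that
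\begin{gather*}
\nabla Z\,(\nabla u,\nabla u)=\omega_1\,\big(c''\,|\partial_su|^2+c\,|\partial_\theta u|^2\big)\;,\\
\operatorname{div}Z=n\,\gamma^2\,\varphi\;,\qquad\Delta\varphi=\big(2\,h\,\gamma-(n-2)\,\gamma^2\big)\,\varphi\;.
\end{gather*}
With $\mathsf e:=\frac12\,|\nabla u|^2+\frac12\,\Lambda_0\,u^2-\frac1p\,u^p$, consider the vector field
\[
\mathcal J[u]:=(Z\cdot\nabla u)\,\nabla u-\mathsf e\,Z+\tfrac{n-2}2\,\gamma^2\,\big(\varphi\,u\,\nabla u-\tfrac12\,u^2\,\nabla\varphi\big)\;.
\]
By~\eqref{EL}, its divergence is
\[
\nabla Z\,(\nabla u,\nabla u)-\mathsf e\operatorname{div}Z+\tfrac{n-2}2\,\gamma^2\,\Big(\varphi\,\big(|\nabla u|^2+\Lambda_0\,u^2-u^p\big)-\tfrac12\,u^2\,\Delta\varphi\Big)\;.
\]
The terms in $u^p$ cancel because $\frac np=\frac{n-2}2$. The coefficient of $\gamma^2\,\varphi\,u^2$ is
\[
\tfrac{n-2}4\,\big((n-2)\,\gamma^2-2\,h\,\gamma\big)-\Lambda_0=\tfrac14\,\big((n-2)\,\gamma-h\big)^2-\Lambda=\Lambda_\star(p)-\Lambda\;,
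\]
since $(n-2)\,\gamma-h=\frac{m-1}\gamma-\gamma$. We arrive at
\begin{equation}\label{KW}
\operatorname{div}\mathcal J[u]=\omega_1\,\Big[(c''-\gamma^2c)\,|\partial_su|^2+(1-\gamma^2)\,c\,|\partial_\theta u|^2+\gamma^2\,\big(\Lambda_\star(p)-\Lambda\big)\,c\,u^2\Big]\;.
\end{equation}

\subsubsection*{5. The flux at infinity}

The function $z:=u-\bar u$ solves $-\Delta z+\Lambda_0\,z=W\,z$, where $W$ is bounded and tends to $0$ at infinity. Let $\chi:=e^{\gamma\min\{s,r\}}$ for $r>0$. Since $z$ has zero average on the spheres, we get
\begin{multline*}
(\Lambda+m-1)\int_\C\chi^2z^2\le\int_\C\big(|\nabla(\chi\,z)|^2+\Lambda_0\,\chi^2z^2\big)\\
=\int_\C\big(W\chi^2+|\nabla\chi|^2\big)\,z^2\le\int_\C(W+\gamma^2)\,\chi^2z^2\,.
\end{multline*}
We have $\gamma^2\le m-1$, and $W\le\Lambda/2$ outside a compact set. Letting $r\to\infty$, we deduce that $e^{\gamma s}z\in H^1(\C)$.

Let $\Phi(r)$ be the flux of $\mathcal J[u]$ through $\{s=r\}$. Both $Z$ and $\varphi$ are odd under the reflection, so the flux of $\mathcal J[\bar u]$ is $-\,\Phi(r)$. Taking the difference, we obtain
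\[
|\Phi(r)|\le C\int_{\{s=r\}}\big(u+|\nabla u|\big)\,e^{\gamma s}\,\big(|z|+|\nabla z|\big)\;.
\]
The right-hand side is integrable in $r$. Hence $\Phi(r_j)\to0$ along some sequence $r_j\to\infty$.

\subsubsection*{6. Conclusion: proof of Theorem~\ref{Thm:Cylinder}}

By~\eqref{c} and the assumptions, the three coefficients in the bracket of~\eqref{KW} are non-negative, and at least one of them is positive. Suppose that $u$ depends on $\theta$. By Lemma~\ref{Lem:Derivatives}, the bracket is strictly larger at $(s,\theta)$ than at $(s,\pi-\theta)$ if $s>0$ and $0<\theta<\frac\pi2$. Thus $\Phi(r)=\int_{\{s<r\}}\operatorname{div}\mathcal J[u]$ is positive and increasing. This contradicts Step~5.\qed

\begin{remark}\label{Rem:Breaking}
If a minimizer $u$ does not depend on $\omega$, the second variation in the direction $\omega_1u$ gives
\[
(m-1)\int_\C u^2\ge(p-2)\int_\C u^p\ge(p-2)\,\Lambda\int_\C u^2\,.
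\]
Symmetry is therefore broken for $\Lambda>\frac{m-1}{p-2}$; compare with~\cite{GM} for $\alpha=0$. By~\eqref{gamma}, the ratio of $\Lambda_\star(p)$ to this bound tends to $1$ as $p\to2$. For $k\ge1$, our results do not locate the threshold between these two values.
\end{remark}

\end{document}
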